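\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SP}{\mathcal{P}}
\newcommand{\SV}{\mathcal{V}}
\newcommand{\bfD}{\mathbf{D}}
\newcommand{\BDChol}{\mathbf{D}^{\mathrm b}_{\mathrm{hol}}}
\newcommand{\BDCrh}{\mathbf{D}^{\mathrm b}_{\mathrm{rh}}}
\newcommand{\BEC}{\mathbf{E}^{\mathrm b}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\SolE}{\mathrm{Sol}^{\mathrm E}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Lap}{\mathrm{Lap}}
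\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Dotimes}{\overset{D}{\otimes}}
\newcommand{\simto}{\overset{\sim}{\longrightarrow}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}

\title{Galois Symmetries of the Irregular\\ Riemann--Hilbert Correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The irregular Riemann--Hilbert correspondence commutes with the six operations,
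extends the classical correspondence and preserves exponentials.
We show that these properties do not determine it: algebraic holonomic
$\D$-modules have a large group of symmetries which fix the regular modules and
the exponentials. A simple module has a finite orbit if and only if it occurs in
the Laplace transform of a regular holonomic module, and if and only if the
isomonodromic deformation which rescales its exponential factors is algebraic.
In general this deformation generates a differential field, which the six
operations cannot enlarge. We deduce that the regular modules together with
countably many other modules never generate all holonomic $\D$-modules.
\end{abstract}

\section{Introduction}

M. Kashiwara \cite{Kas84} identified regular holonomic $\D$-modules with
perverse sheaves. Three decades later, building on the work of K.S. Kedlaya
\cite{Ked11} and T. Mochizuki \cite{Moc11}, A. D'Agnolo and M. Kashiwara
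\cite{DK16} embedded all holonomic $\D$-modules into $\RR$-constructible
enhanced ind-sheaves. The image was described by Mochizuki \cite{Moc16} through
a curve test and by Y. Ito \cite{Ito19,Ito20} through normal forms on blow-ups
(see also \cite{Kuw21}). The outcome is an equivalence
\begin{equation}\label{eq:RH}
\SolE_X:\BDChol(\D_X)^{\op}\simto\BEC_{\CC\text{-}c}(\I\CC_X)
\end{equation}
onto the category of $\CC$-constructible enhanced ind-sheaves.

An $\RR$-constructible enhanced ind-sheaf is by definition locally induced from
an ordinary constructible sheaf on $X\times\RR$. It is natural to hope that the
$\CC$-constructible ones come, by taking real parts, from ordinary
$\CC$-constructible sheaves on $X\times\CC$. For $\D$-modules this is the method
of Laplace. It attaches to a regular holonomic module $F$ on $X\times\Aff^1$ the
complex
\[
\Lap(F):=\bfD p_\ast(F\Dotimes\E^w),
\]
where $w$ is the coordinate of $\Aff^1$ and $p$ is the projection to $X$.
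Which modules are reached in this way? Can all modules be reached after adjoining
some further special ones? And is \eqref{eq:RH} determined by its values on
regular and exponential modules and by its compatibility with the six operations?

In this paper we answer these questions for algebraic $\D$-modules, by means of a
Galois theory. By a \emph{symmetry} we mean a family $\Theta$ of $\CC$-linear
t-exact auto-equivalences of the categories $\BDChol(\D_X)$ which commutes with
the six operations and fixes the regular holonomic complexes and $\E^w$
(Definition \ref{def:sym}). Thus $\SolE\circ\Theta$ is another equivalence with
the properties just listed.

Multiplying the exponential factors of a simple holonomic module $M$ by a
parameter $\lambda$, without changing the Stokes data, gives a deformation of
$M$. Its coefficients are functions of $\lambda$, typically Painlev\'e
transcendents. We call the smallest algebraically closed extension of
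$\CC(\lambda)$ over which this deformation is defined the
\emph{Painlev\'e field} $\SP(M)$ (Definition \ref{def:P}). Its transcendence
degree over $\CC(\lambda)$ is the \emph{level} $\ell(M)$. For a class $\N$ of
simple holonomic modules, $\langle\N\rangle$ denotes the class of simple modules
obtained from $\N$, $\E^w$ and \emph{all} regular holonomic modules by the six
operations and by taking constituents (Definition \ref{def:gen}). Our main result
is the following.

\begin{theorem}\label{thm:main}
For a simple holonomic $\D$-module $M$ on a smooth quasi-projective complex
variety $X$, the following conditions are equivalent.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[\rm(a)] $M$ is a constituent of $\Lap(F)$ for a regular holonomic module
$F$ on $X\times\Aff^1$.
\item[\rm(b)] $M\in\langle\emptyset\rangle$.
\item[\rm(c)] The orbit of $M$ under all symmetries is finite.
\item[\rm(d)] The orbit of $M$ under all symmetries is at most countable.
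\item[\rm(e)] $\SP(M)$ is algebraic over $\CC(\lambda)$.
\end{itemize}
\end{theorem}

We say that such a module is of \emph{Laplace type}. For the other modules the
Painlev\'e field controls what integral transforms can produce.

\begin{theorem}\label{thm:field}
The field $\SP(M)$ is stable under $d/d\lambda$. If $M\in\langle\N\rangle$, then
$\SP(M)$ is contained in the algebraic closure of the compositum of
$\CC(\lambda)$ and the fields $\SP(N)$, $N\in\N$.
\end{theorem}

\begin{theorem}\label{thm:nongen}
Let $d\geq0$, and let $\N$ be a class of simple holonomic modules of which fewer
than $2^{\aleph_0}$ have level greater than $d$. Then there is a simple holonomic
module on $\Aff^1$ which does not belong to $\langle\N\rangle$.
\end{theorem}

For instance, $\N$ may consist of any countable set of modules together with all
irreducible connections on curves with bounded genus, number of punctures, rank
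and slopes (Corollary \ref{cor:bound}).

The group of symmetries is already very large in rank two. For $(a,b)\in\CC^2$,
let $N_{a,b}$ be the connection on $\Aff^1$ given by
\begin{equation}\label{eq:Nab}
\frac{d\Psi}{dx}=
\begin{pmatrix}-b&x^2+ax+a^2+\frac12\\ 4(x-a)&b\end{pmatrix}\Psi .
\end{equation}
These modules are simple and pairwise non-isomorphic. They have the same formal
type, and differ only by their Stokes multipliers.

\begin{theorem}\label{thm:PI}
Every bijection between two finite subsets of $\{N_{a,b}\}_{(a,b)\in\CC^2}$ is
induced by a symmetry. No $N_{a,b}$ belongs to the class generated by all the
others.
\end{theorem}

The proofs rest on one observation. Enhanced ind-sheaves carry an action of
$\RR_{>0}$ by dilation of the extra variable, and algebraic $\D$-modules carry an
action of $\Aut(\CC)$. The equivalence \eqref{eq:RH} puts both actions on the
same categories. They do not commute, and our symmetries are their commutators.
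For the implication from (e) to (a), we build a module on which a dilation acts
as a change of the variable $\lambda$. Its Fourier transform is fixed by this
dilation, and is therefore regular.

\begin{remark}
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(1)]
Classes of the kind $\langle\emptyset\rangle$ were considered by M. Kontsevich
\cite{Kon09}, and by C. Sabbah \cite[\S1.7]{Sab18} under the name of modules of
exponential-regular origin. They contain the exponential Gauss--Manin systems
\cite{HR08} and, by D. Arinkin \cite{Ari10}, the rigid irreducible connections on
the projective line. It is well known that inserting a parameter in the
exponential of such a Gauss--Manin system gives an algebraic isomonodromic
deformation; this is the idea behind the implication from (a) to (e).
\item[(2)]
Deformations with constant Stokes data go back to \cite{JMU81}. The rescaling of
good meromorphic flat bundles in any dimension is due to Mochizuki
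\cite[\S4.5]{Moc11}. The interplay of $\Aut(\CC)$ with the regular
Riemann--Hilbert correspondence was exploited by C. Simpson \cite{Sim93}. The
transcendence results that we use are those of E.R. Kolchin \cite{Kol73} and
K. Nishioka \cite{Nis04}.
\item[(3)]
Theorem \ref{thm:main} proves the converse of the second assertion of Theorem
\ref{thm:field} for $\N=\emptyset$. We do not prove it for general $\N$.
Our symmetries are algebraic: they are not claimed to commute with
analytification, or with the classical solution functor on irregular modules.
\end{itemize}
\end{remark}

\section{Preliminary Notions and Results}

We fix the notation and state the results that we quote.

\subsection{$\D$-Modules}
Varieties are smooth and quasi-projective over $\CC$. We refer to \cite{HTT08}
for the operations $\bfD f_\ast$, $\bfD f^\ast$, $\Dotimes$ and $\DD$; here
$\bfD f^\ast$ is the derived inverse image of $\SO$-modules. The remaining
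operations are composites of these and shifts. A \emph{connection} is a vector
bundle with an integrable connection, and $\E^f$ is the exponential module of a
function $f$. Regularity includes regularity at infinity. A \emph{constituent} of
a holonomic complex is a simple subquotient of one of its cohomology modules.
Modules are always counted up to isomorphism.

\begin{definition}\label{def:gen}
Let $\N$ be a class of simple holonomic modules, on arbitrary varieties. We
denote by $\langle\N\rangle$ the smallest class of simple holonomic modules which
contains $\N$, the module $\E^w$ on $\Aff^1$ and all simple regular holonomic
modules, and which contains the constituents of $\bfD f_\ast M$,
$\bfD f^\ast M$, $\DD M$ and $M\Dotimes M'$ whenever it contains $M$ and $M'$.
\end{definition}

By long exact sequences, the complexes whose constituents lie in
$\langle\N\rangle$ are stable under the six operations and under cones.

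For $\tau\in\Aut(\CC)$, base change along $\tau$ gives a variety $X^\tau$ and a
$\tau$-semilinear t-exact equivalence $M\mapsto M^\tau$ from $\BDChol(\D_X)$ to
$\BDChol(\D_{X^\tau})$. It commutes with the operations, preserves regularity,
and sends $\E^{cw}$ to $\E^{\tau(c)w}$.

\subsection{Enhanced Ind-Sheaves}
We use the notation of \cite{DK16,Ito19}. Thus $\pi:X\times\RR_\infty\to X$ is
the projection, $t$ is the coordinate of $\RR$, $e$ is the embedding of sheaves
into enhanced ind-sheaves, $\sh$ is the sheafification, and $\EE^f$ is the
stabilization of $\CC_{\{t+f\geq0\}}$. Ito's $\CC$-constructibility is a
condition on the cohomology objects for the standard t-structure. It asks that
they be locally sums of copies of $\EE^0$ on the strata of a complex
stratification, and that after blow-ups and ramifications along the boundary of
a stratum they take the form $\bigoplus_i\EE^{\Re\varphi_i}$ on sectors, for a
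good set of irregular values $\{\varphi_i\}$.

\begin{fact}[\cite{DK16,Ito19,Ito20}]\label{fact:RH}
Let $X$ be a complex manifold.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[\rm(1)] The functor \eqref{eq:RH} is an equivalence. If $X$ is projective,
the same holds for algebraic holonomic $\D$-modules.
\item[\rm(2)] Up to the usual shifts, $\SolE$ commutes with inverse images,
proper direct images, tensor products and duality.
\item[\rm(3)] $\SolE\simeq e\circ\Sol$ on regular holonomic complexes, and
$\SolE(\E^\varphi)\simeq\EE^{\Re\varphi}$ for a meromorphic function $\varphi$.
\item[\rm(4)] $\sh\circ\SolE\simeq\Sol$, and the standard t-structure of
$\BDChol(\D_X)$ is detected by $\Sol$ through the perverse t-structure.
\end{itemize}
\end{fact}

\subsection{Stokes Filtrations}
Let $Y$ be a projective variety, $D$ a simple normal crossing divisor and
$U=Y\setminus D$. Connections on $U$ are the same as meromorphic flat bundles on
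$(Y^{\an},D)$ \cite{Mal96}. We refer to \cite{Moc11,Sab13} for good meromorphic
flat bundles, their possibly ramified irregular values and their Stokes
filtrations. We use three standard facts.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item The Levelt--Turrittin decomposition at the generic point of a component of
the polar divisor spreads out to a good formal decomposition along a dense
Zariski open subset of that component (see \cite{And07}).
\item A good formal decomposition lifts to a flat decomposition on small sectors
(Hukuhara, Turrittin, Sibuya). This lift splits the Stokes filtrations on the
discs transversal to the divisor.
\item On a disc, an isomorphism between the local systems of two meromorphic
connections is meromorphic if it respects the Stokes filtrations (Deligne,
Malgrange).
\end{itemize}

\begin{fact}\label{fact:Moc}
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[\rm(1)] {\rm\cite{Ked11,Moc11}} After restriction to a suitable dense
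affine open subset $U$, any connection is good on some compactification $(Y,D)$
of $U$.
\item[\rm(2)] {\rm\cite[\S4.5.1]{Moc11}} Let $V$ be good on $(Y,D)$, and let
$\Delta$ be a small disc around $1\in\CC$ with coordinate $\lambda$. There is a
good meromorphic flat bundle on $(Y\times\Delta,D\times\Delta)$, with a coherent
lattice, whose fibre at $\lambda=1$ is $V$ and whose irregular values are those
of $V$ multiplied by $\lambda$.
\end{itemize}
\end{fact}

\begin{lemma}\label{lem:mero}
Let $V_1,V_2$ be connections on $U$ and $g:V_1^{\an}\simto V_2^{\an}$ a flat
isomorphism on $U^{\an}$. Suppose that every component of $D$ meets a coordinate
polydisc $(z,y)$, with $D=\{z=0\}$, such that $g$ respects the Stokes
filtrations on each disc $y=\mathrm{const}$. Then $V_1\simeq V_2$.
\end{lemma}

\begin{proof}
In algebraic frames write $g=\sum_n g_n(y)z^n$. For each $y$ we have $g_n(y)=0$
for $n\ll0$. By Baire's theorem and the identity theorem, the bound is
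independent of $y$. The identity theorem propagates it along a dense Zariski open
subset of the component, and Hartogs' theorem shows that $g$ is meromorphic on
$Y$. The same holds for $g^{-1}$, and we conclude by GAGA.
\end{proof}

\subsection{Fields of Definition}
Let $F\subset\Omega$ be fields of characteristic zero, with $\Omega$
algebraically closed. Let $U$ be a smooth affine variety over $F$, and $V$ a
connection on $U_\Omega$ relative to $\Omega$. We say that $V$ is \emph{defined
over} an intermediate field $K$ if it is isomorphic to the base change of a
connection on $U_K$. The next lemma is a variant of the existence of canonical
bases in model theory.

\begin{lemma}\label{lem:moduli}
There is a smallest algebraically closed intermediate field $F\{V\}$ over which
$V$ is defined. It has finite transcendence degree over $F$.
\end{lemma}

\begin{proof}
We may assume that $F$ is algebraically closed. The connection $V$ is given by
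finitely many data. Choose an algebraically closed field of definition $K$ of
minimal transcendence degree $n$. Then $V\simeq V_s$ for a family of connections
over an integral affine $F$-scheme $S$ of finite type and dimension $n$, and a
generic point $s\in S(K)$ with $K=\overline{F(s)}$.

Let $K'$ be another algebraically closed field of definition, and let
$Z\subset S_{K'}$ be the smallest closed subvariety containing $s$. The
isomorphism between $V_s$ and a model over $K'$ is defined over a finitely
generated $K'[s]$-subalgebra of $\Omega$. By Chevalley's theorem, $V_z\simeq V$
for all $\Omega$-points $z$ of a dense open subset of $Z$. If $\dim Z>0$, some
regular function on $S$ is non-constant on $Z$, and takes a value in $F$ at such
a point $z$. Then $F(z)$ has transcendence degree less than $n$, which is
impossible. Hence $s\in S(K')$ and $K\subset K'$.
\end{proof}

By the Nullstellensatz, two connections over $\Omega$ which become isomorphic
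over an extension are isomorphic. So $F\{V\}$ does not change when $\Omega$ is
enlarged, and its formation is compatible with embeddings of algebraically closed
fields. For $F\subset F'\subset\Omega$, the definition gives
\begin{equation}\label{eq:base}
F'\{V\}=\overline{F'\cdot F\{V\}} .
\end{equation}

\subsection{Differential Algebra}
Let $\MM$ be the field of convergent Puiseux series in $\lambda-1$, with the
derivation $\partial=d/d\lambda$. It is algebraically closed, and its field of
constants is $\CC$.

\begin{fact}[{\cite[Chapter VI, \S7]{Kol73}}]\label{fact:Kol}
Let $A$ be a complex abelian variety, $v\in\operatorname{Lie}A$ and
$P=\exp((\lambda-1)v)\in A(\MM)$. Let $L\subset\MM$ be an algebraically closed
differential subfield containing $\CC$. Then the smallest closed subvariety of
$A_L$ containing $P$ is a translate of an abelian subvariety of $A$.
\end{fact}

Indeed $P$ is an $A$-primitive over $L$, and the abelian subvariety is the Galois
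group of the strongly normal extension $L(P)/L$.

\begin{fact}[{\cite{Nis04}, see also \cite{NP14}}]\label{fact:Nis}
If $y_1,\dots,y_n$ are distinct solutions of $y''=6y^2+t$, meromorphic on a
disc, then $y_1,y_1',\dots,y_n,y_n'$ are algebraically independent over $\CC(t)$.
\end{fact}

\section{Main Result}

We construct the symmetries and the Painlev\'e fields, and then prove Theorem
\ref{thm:main}.

\subsection{Rescaling}
For a real number $c>0$, let $\rho_c$ be the auto-equivalence of
$\BEC(\I\CC_X)$ given by the direct image under $(x,t)\mapsto(x,ct)$. This map is
an automorphism of $X\times\RR_\infty$ over $X$ which is additive in $t$ and
preserves $\{t\geq0\}$. Hence $\rho_c$ is exact for the standard t-structure and
commutes with the six operations and with the functors
$\pi^{-1}\CC_Z\otimes(\cdot)$. Moreover
\[
\rho_c\circ e\simeq e,\qquad \sh\circ\rho_c\simeq\sh,\qquad
\rho_c\,\EE^f\simeq\EE^{cf}.
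\]
A multiple of a good set of irregular values is good, so $\rho_c$ and its inverse
$\rho_{1/c}$ preserve $\CC$-constructibility. By Fact \ref{fact:RH} (1), on every
complex manifold there is an auto-equivalence $R_c$ of $\BDChol(\D_X)$ such that
\[
\SolE\circ R_c\simeq\rho_c\circ\SolE .
\]
For a variety $X$, choose an open embedding $j:X\to\overline X$ into a projective
variety whose complement $D$ is a divisor, and put
$R_cM:=(R_c\,\bfD j_\ast M)|_X$.

\begin{proposition}\label{prop:R}
The functors $R_c$ are $\CC$-linear t-exact auto-equivalences of the algebraic
categories $\BDChol(\D_X)$, and $R_cR_{c'}\simeq R_{cc'}$. They commute with
$\bfD f_\ast$, $\bfD f^\ast$, $\Dotimes$ and $\DD$. They are isomorphic to the
identity on $\BDCrh(\D_X)$, and $R_c\,\E^f\simeq\E^{cf}$.
\end{proposition}

\begin{proof}
For projective varieties this follows from Fact \ref{fact:RH}. In particular
$R_c$ commutes with the localization
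$(\cdot)(\ast D)=(\cdot)\Dotimes\SO(\ast D)$, because $\SO(\ast D)$ is regular.
So it preserves the essential image of $\bfD j_\ast$.

A morphism $f:X\to X'$ extends to $\bar f:\overline X\to\overline{X'}$ for a
suitable $\overline X$. Then $\bfD j_\ast$ transforms $\bfD f_\ast$,
$\bfD f^\ast$, $\Dotimes$ and $\DD$ into $\bfD\bar f_\ast$,
$(\bfD\bar f^\ast\,\cdot\,)(\ast D)$, $\Dotimes$ and $(\DD\,\cdot\,)(\ast D)$.
All of these commute with $R_c$. Taking $f=\mathrm{id}$ shows that $R_c$ does not
depend on $\overline X$, and the assertions follow.
\end{proof}

\begin{lemma}\label{lem:Stokes}
Let $V$ be a connection on $U=Y\setminus D$. Then $R_cV$ is a connection, and
$(R_cV)^{\an}\simeq V^{\an}$ on $U^{\an}$. On every disc transversal to $D$, the
irregular values of $R_cV$ are those of $V$ multiplied by $c$, and this
isomorphism identifies the two Stokes filtrations after reindexing by
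$\varphi\mapsto c\varphi$.
\end{lemma}

\begin{proof}
The analytic functor $R_c$ commutes with restriction to $U^{\an}$, where $V$ is a
flat bundle and hence a regular holonomic analytic module. This proves the first
assertion. It also commutes with the inverse image to a disc and with
ramification, so we may work with an unramified connection on a disc.

On a small sector $S$, a sectorial decomposition of $V$ gives an isomorphism
$\pi^{-1}\CC_S\otimes\SolE(V)\simeq\bigoplus_i\EE^{\Re\varphi_i}_S$. Applying
$\rho_c$, we get
$\pi^{-1}\CC_S\otimes\SolE(R_cV)\simeq\bigoplus_i\EE^{\Re c\varphi_i}_S$, with
the same decomposition of the local system. A non-zero morphism
$\EE^f_S\to\EE^g_S$ exists only if $g-f$ is bounded above. So any decomposition of
this form has the irregular values of the connection as its exponents, and splits
its Stokes filtration (see \cite{DK18}).
\end{proof}

\begin{lemma}\label{lem:reg}
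Let $M$ be a holonomic module. If $R_cM\simeq M$ for some $c\neq1$, then $M$ is
regular.
\end{lemma}

\begin{proof}
By the curve criterion \cite[Theorem 6.1.6]{HTT08} and Proposition \ref{prop:R},
we may assume that $M$ is a connection on a curve. Its irregular values at a
puncture form a finite set which is stable under multiplication by $c$. Hence
they vanish.
\end{proof}

The next lemma recognizes $R_c$ in isomonodromic families.

\begin{lemma}\label{lem:family}
Let $\Delta$ be a disc, $\chi$ a holomorphic function on $\Delta$, and $\SV$ a
meromorphic flat bundle on $(Y\times\Delta,D\times\Delta)$. Suppose that every
component of $D$ contains a smooth point $x$ of $D$ such that $\SV$ is good near
$\{x\}\times\Delta$, with irregular values $\chi\cdot\varphi_i$, where the
$\varphi_i$ do not depend on the point of $\Delta$. If $\chi$ is real and positive
along a path from $s_0$ to $s_1$, then $\SV_{s_1}\simeq R_c\SV_{s_0}$ with
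$c=\chi(s_1)/\chi(s_0)$.
\end{lemma}

\begin{proof}
Fix a disc transversal to $D$ near $x$, and a direction on it. Locally along the
path, $\SV$ has a flat sectorial decomposition around this direction, and parallel
transport preserves its summands. At each point of the path, the order of the
$\chi\varphi_i$ in this direction is the order of the $\varphi_i$. So the parallel
transport $\SV_{s_0}^{\an}\simto\SV_{s_1}^{\an}$ identifies the Stokes
filtrations after reindexing by $c$. Apply Lemmas \ref{lem:Stokes} and
\ref{lem:mero}.
\end{proof}

\subsection{Symmetries}

\begin{definition}\label{def:sym}
A \emph{symmetry} $\Theta$ is a family of $\CC$-linear t-exact triangulated
auto-equivalences of $\BDChol(\D_X)$, one for each variety $X$, such that
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(i)] $\Theta$ commutes with $\bfD f_\ast$, $\bfD f^\ast$, $\Dotimes$ and
$\DD$ up to isomorphisms of functors,
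\item[(ii)] $\Theta$ is isomorphic to the identity on $\BDCrh(\D_X)$,
\item[(iii)] $\Theta(\E^w)\simeq\E^w$.
\end{itemize}
\end{definition}

Up to isomorphism, symmetries form a group under composition.

\begin{proposition}\label{prop:comm}
Let $c>0$, and let $\tau\in\Aut(\CC)$ satisfy $\tau(c)=c$. Then
\[
\Theta_{c,\tau}(M):=R_{1/c}\Big(\big(R_c(M^{\tau^{-1}})\big)^{\tau}\Big)
\]
defines a symmetry. If $X$ and $M$ are defined over the fixed field of $\tau$,
then
\begin{equation}\label{eq:theta}
R_c\,\Theta_{c,\tau}(M)\simeq(R_cM)^\tau .
\end{equation}
\end{proposition}

\begin{proof}
The four functors in the composite are t-exact equivalences which commute with
the operations. Two are linear and the other two are semilinear for $\tau^{-1}$
and $\tau$, so the composite is $\CC$-linear. On regular complexes both rescalings
are isomorphic to the identity, and the conjugations cancel. Finally
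$\Theta_{c,\tau}(\E^w)\simeq\E^{c^{-1}\tau(c)w}=\E^w$. The last assertion holds
because $M^{\tau^{-1}}\simeq M$.
\end{proof}

\begin{lemma}\label{lem:finite}
A module $M\in\langle\N\rangle$ has a finite orbit under the symmetries which fix
every member of $\N$.
\end{lemma}

\begin{proof}
The members of $\N$, the regular modules and $\E^w$ are fixed. If $M$ and $M'$
have finite orbits, so do $\bfD f_\ast M$, $\bfD f^\ast M$, $\DD M$ and
$M\Dotimes M'$. So do their constituents, because a holonomic complex has finitely
many constituents and symmetries are t-exact.
\end{proof}

\subsection{Painlev\'e Fields}
Let $M$ be a simple holonomic module on $X$. A \emph{model} of $M$ is an
irreducible connection $V$ on a smooth dense affine open subset $U$ of the support
of $M$, such that $M$ is the minimal extension of $V$ and $V$ is good on a
compactification $(Y,D)$ of $U$. Models exist by Fact \ref{fact:Moc} (1).
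If $i:U\to X$ is the inclusion, then $M$ is the unique simple submodule of
$\bfD i_\ast V$, and $V$ is a shift of $\bfD i^\ast M$. Hence two symmetries agree
on $M$ if and only if they agree on $V$.

Consider the deformation of $V$ in Fact \ref{fact:Moc} (2). By Lemma
\ref{lem:family}, its fibre at a real point $c\in\Delta$ is $R_cV$. By relative
GAGA for $Y\times\Delta\to\Delta$, its germ along $\lambda=1$ is algebraic over
the ring of convergent power series in $\lambda-1$. Extending scalars, we obtain
a connection $T(V)$ on $U_\MM$ relative to $\MM$. It carries an action of
$\partial$ which commutes with the connection.

\begin{definition}\label{def:P}
We put $\SP(V):=\CC(\lambda)\{T(V)\}\subset\MM$. This field does not depend on the
model (Corollary \ref{cor:incl} below). We call it the \emph{Painlev\'e field}
$\SP(M)$, and we denote by $\ell(M)$ its transcendence degree over $\CC(\lambda)$.
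\end{definition}

We compare $T(V)$ with $R_cV$ by evaluation. Let $k\subset\CC$ be a countable
algebraically closed field over which $U$ is defined, and let
$s_1,\dots,s_m\in\MM$. These series are analytic functions on an interval
$(1,1+\varepsilon)$. For $c$ in this interval outside a countable set, no non-zero
element of $k[\lambda,s_1,\dots,s_m]$ vanishes at $c$. We call such a $c$
\emph{general}. Evaluation at a general $c$ extends to a $k$-embedding
\[
\ev_c:\overline{k(\lambda,s_1,\dots,s_m)}\longrightarrow\CC .
\]
We always include among the $s_j$ the finitely many coefficients of the
connections and isomorphisms under consideration. Then $\ev_c$ carries $T(V)$ to
$R_cV$, and therefore
\begin{equation}\label{eq:ev}
\ev_c\big(k(\lambda)\{T(V)\}\big)=k(c)\{R_cV\}.
\end{equation}

\begin{proposition}\label{prop:move}
Let $V,V_1,\dots,V_m$ be models, with $m\geq0$. Suppose that the orbit of $V$
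under the symmetries which fix $V_1,\dots,V_m$ is at most countable. Then $\SP(V)$
is contained in the algebraic closure of $\CC(\lambda)\SP(V_1)\cdots\SP(V_m)$.
\end{proposition}

\begin{proof}
Choose $k$ so that all the models are defined over it. Put
$K=k(\lambda)\{T(V)\}$, and let $L$ be the algebraic closure of the compositum of
$k(\lambda)$ and the fields $k(\lambda)\{T(V_j)\}$. By \eqref{eq:base} it suffices
to show that $K\subset L$.

Suppose not. For a general $c$, put $K'=\ev_c(K)$ and $L'=\ev_c(L)$. Let
$\tau\in\Aut(\CC/L')$. Then $\tau$ fixes $k$ and $c$, and each $R_cV_j$ is defined
over $L'$. By \eqref{eq:theta}, the symmetry $\Theta_{c,\tau}$ fixes every $V_j$.
By \eqref{eq:theta} and \eqref{eq:ev},
\[
k(c)\{R_c\,\Theta_{c,\tau}(V)\}=\tau(K').
\]
The field $K'$ contains an element which is transcendental over the countable
field $L'$. So the countable fields $\tau(K')$ cover $\CC\setminus L'$, and there
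are uncountably many of them. Hence there are uncountably many modules
$\Theta_{c,\tau}(V)$, contrary to the assumption.
\end{proof}

\begin{corollary}\label{cor:incl}
The field $\SP(M)$ does not depend on the model. If $M\in\langle\N\rangle$, it is
contained in the algebraic closure of the compositum of $\CC(\lambda)$ and the
$\SP(N)$, $N\in\N$.
\end{corollary}

\begin{proof}
For the first assertion, apply Proposition \ref{prop:move} to two models of $M$.
For the second, we may assume that $\N$ is finite. Then use Lemma
\ref{lem:finite} and Proposition \ref{prop:move}.
\end{proof}

We also need the Kodaira--Spencer map. Put $K=\SP(M)$, and let $V_K$ be a
connection on $U_K$ with $V_K\otimes_K\MM\simeq T(V)$. Since $U$ is affine, a
derivation $\delta\in\Der_\CC(K)$ lifts to a derivation of the module $V_K$. The
commutator of the lift with the connection is a closed $1$-form with values in
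$\End V_K$. This defines a $K$-linear map
\[
\kappa:\Der_\CC(K)\longrightarrow H^1_{\mathrm{dR}}(U_K/K,\End V_K),
\]
and $\kappa(\delta)=0$ exactly when some lift commutes with the connection. The
same construction for derivations $K\to\MM$ gives the map $\kappa\otimes_K\MM$.
As $\partial$ acts on $T(V)$, we have
\begin{equation}\label{eq:KS}
\partial|_K\in(\ker\kappa)\otimes_K\MM .
\end{equation}

\subsection{Modules of Laplace Type}

\begin{proposition}\label{prop:Lap}
If $\ell(M)=0$, then $M$ is a constituent of $\Lap(F)$ for a regular holonomic
module $F$ on $X\times\Aff^1$.
\end{proposition}

\begin{proof}
Let $V$ be a model of $M$, on $U$.

\emph{Step 1: an algebraic family.}
Here $K=\overline{\CC(\lambda)}$. By \eqref{eq:KS}, the derivation $\partial$ acts
on $V_K$ and commutes with the connection. So we obtain a connected curve $B$, an
\'etale map $\lambda:B\to\Aff^1$ with $\CC(B)\subset K$, and a connection $\SV$ on
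$U\times B$ whose relative connection induces $T(V)$. The inclusion
$\CC(B)\subset\MM$ gives an arc $b:(1,1+\varepsilon)\to B$ with $\lambda(b(c))=c$.
For small $\varepsilon$, which we now fix, we have
\[
\SV_{b(c)}\simeq R_cV\qquad(1<c<1+\varepsilon).
\]
In particular $\SV$ is irreducible. It is determined only up to a twist by a rank
one connection on $B$. The next step removes this ambiguity up to a finite set.

\emph{Step 2: a finite set.}
Fix a point $x\in U(\CC)$. Consider the simple holonomic modules $W$ on
$U\times\Aff^1$ which restrict to a non-zero connection on $U\times B'$ for some
dense open $B'\subset\Aff^1$. They correspond bijectively to the irreducible
connections on $U_{\CC(\lambda)}$ relative to $\CC$. Write $\nu^\ast$ and
$\nu_\ast$ for extension and restriction of scalars between $\CC(\lambda)$ and
$\CC(B)$; these functors are adjoint on both sides. Let $H(W)$ be the space of
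morphisms $\SV\to\nu^\ast W$ of connections on $U_{\CC(B)}$ relative to $\CC(B)$.
It is a finite-dimensional differential module over $\CC(B)$. Let $\Sigma$ be the
set of those $W$ such that
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(i)] $H(W)\neq0$,
\item[(ii)] the differential module $W|_x$ over $\CC(\lambda)$ has a trivial
constituent.
\end{itemize}
We claim that $\Sigma$ is finite and non-empty.

For an irreducible differential module $E$ over $\CC(B)$ we have
\[
\Hom\big(\nu_\ast(\SV\otimes E),W\big)=\Hom\big(E,H(W)\big).
\]
In characteristic zero, tensor products and $\nu_\ast$ preserve semisimplicity.
So (i) holds if and only if $W$ is a direct summand of $\nu_\ast(\SV\otimes E)$
for some irreducible $E$. For the same reason, $\nu_\ast(\SV|_x\otimes E)$ has a
trivial constituent if and only if $\SV|_x\otimes E$ has one, that is, if and only
if the dual of $E$ is a constituent of $\SV|_x$. The set of such $E$ is finite and
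non-empty. Each of them contributes at least one element of $\Sigma$, and finitely
many. This proves the claim.

\emph{Step 3: homogeneity.}
If $c$ is transcendental over a countable field of definition of $\SV$ and $W$,
then $b(c)$ is a generic point of $B$ over that field. Spaces of morphisms commute
with field extensions. Hence, for all but countably many $c\in(1,1+\varepsilon)$,
\begin{equation}\label{eq:H}
\dim H(W)=\dim\Hom(R_cV,W_c),
\end{equation}
where $W_c$ is the restriction of $W$ to $U\times\{c\}$.

Fix $r\in(1,1+\varepsilon)$, and let $m$ be the automorphism
$(u,\lambda)\mapsto(u,r\lambda)$ of $U\times\Aff^1$. For $W\in\Sigma$ define the
simple module $W'$ by $m^\ast W'\simeq R_rW$. By Proposition \ref{prop:R} we have
$W'_{rc}\simeq R_r(W_c)$. Therefore
\[
\Hom(R_{rc}V,W'_{rc})\simeq\Hom(R_cV,W_c)\neq0
\]
for uncountably many $c$ with $1<c<rc<1+\varepsilon$. By \eqref{eq:H}, $W'$
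satisfies (i). It also satisfies (ii), because $R_r$ is exact, commutes with
restriction to $\{x\}\times B'$ and fixes the trivial connection. Thus
$W\mapsto W'$ is an injective map from the finite set $\Sigma$ to itself. For
$G=\bigoplus_{W\in\Sigma}W$ we conclude that
\begin{equation}\label{eq:hom}
R_rG\simeq m^\ast G .
\end{equation}

\emph{Step 4: Fourier transform.}
Let $q_1$ and $q_2$ be the projections from
$U\times\Aff^1_\lambda\times\Aff^1_w$ to $U\times\Aff^1_\lambda$ and
$U\times\Aff^1_w$. The partial Fourier transform
\[
F_0:=\bfD q_{2\ast}\big(\bfD q_1^\ast G\Dotimes\E^{-\lambda w}\big)
\]
is a holonomic module. By Proposition \ref{prop:R}, \eqref{eq:hom} and the change
of variable $\lambda\mapsto r\lambda$,
\[
R_rF_0\simeq
\bfD q_{2\ast}\big(\bfD q_1^\ast m^\ast G\Dotimes\E^{-r\lambda w}\big)\simeq F_0 .
\]
So $F_0$ is regular, by Lemma \ref{lem:reg}.

Fourier inversion and base change give
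$G_c\simeq\bfD p_\ast(F_0\Dotimes\E^{cw})$. Since $F_0$ is regular, the right
hand side is $R_c\Lap(F_0)$. For a suitable $c$, the connection $G_c$ contains the
irreducible connection $R_cV$, by \eqref{eq:H}. Hence $V\subset\Lap(F_0)$.
The embedding $i:U\to X$ is affine, so $\bfD i_\ast$ is exact, and
$F=\bfD(i\times\mathrm{id})_\ast F_0$ is a regular holonomic module. We obtain
\[
M\subset\bfD i_\ast V\subset\bfD i_\ast\Lap(F_0)\simeq\Lap(F).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Condition (a) implies (b) by definition, (b) implies (c) by Lemma
\ref{lem:finite}, and (c) implies (d). Condition (d) implies (e) by Proposition
\ref{prop:move} with $m=0$. Finally (e) implies (a) by Proposition
\ref{prop:Lap}.
\end{proof}

\section{Modules of Positive Level}

We now turn to the modules which are moved by symmetries, and prove Theorems
\ref{thm:field}, \ref{thm:nongen} and \ref{thm:PI}.

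\subsection{The Derivation of a Painlev\'e Field}

\begin{proposition}\label{prop:diff}
Let $V$ be a model of $M$, on $U$, and let $K=\SP(M)$. Then $\kappa$ is injective
on $\Der_{\CC(\lambda)}(K)$. The field $K$ is stable under $\partial$, and
\[
\ell(M)\leq\dim H^1_{\mathrm{dR}}(U,\End V).
\]
\end{proposition}

\begin{proof}
Suppose that $\delta\neq0$, $\delta(\lambda)=0$ and $\kappa(\delta)=0$. Spreading
out, we find a connected affine variety $S$ with $\overline{\CC(S)}=K$, on which
$\lambda$ is a function and $\delta$ is a nowhere vanishing vector field, and a
family $(V_s)_{s\in S}$ of connections on $U$ inducing $V_K$, with a commuting
action of $\delta$. Let $k\subset\CC$ be a countable algebraically closed field
over which these data and $(Y,D,V)$ are defined.

The field $k(\lambda)\{T(V)\}$ is contained in $\overline{k(S)}$. By
\eqref{eq:base} its transcendence degree over $k$ is at least $\dim S$, so the
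two fields are equal. A point $s\in S(\CC)$ which is generic over $k$ defines an
embedding $k(S)\to\CC$. For such a point we therefore have
\begin{equation}\label{eq:generic}
k(\lambda(s))\{V_s\}=\overline{k(s)} .
\end{equation}
Any two generic points are conjugate under $\Aut(\CC/k)$, and $\ev_c$ defines one
of them. So $V_s\simeq(R_cV)^\tau$ for some $\tau\in\Aut(\CC/k)$ with
$\tau(c)=\lambda(s)$. The set of irregular values of $V$ at the generic point of a
component of $D$ is defined over $k$. Hence the irregular values of $V_s$ there
are those of $V$ multiplied by $\lambda(s)$.

Fix a generic point $s_0$, and let $\Delta$ be a small disc around $s_0$ in the
integral curve of $\delta$. The function $\lambda$ is constant on $\Delta$.
No proper closed $k$-subvariety of $S$ contains $\Delta$, so all but countably
many points of $\Delta$ are generic. The action of $\delta$ makes the family into
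a meromorphic flat bundle on $Y\times\Delta$. For each component $D'$ of $D$, the
family is good along a dense open subset of $D'\times S$ defined over $k$, and
this subset meets $D'\times\{s_0\}$. After shrinking $\Delta$, we can thus apply
Lemma \ref{lem:family} with $\chi=1$. It gives $V_s\simeq V_{s_0}$ for all
$s\in\Delta$. By \eqref{eq:generic}, uncountably many points of $\Delta$ then have
their coordinates in the countable field $\overline{k(s_0)}$. This contradiction
proves the injectivity.

It follows that $\delta\mapsto\delta(\lambda)$ is injective on $\ker\kappa$. By
\eqref{eq:KS}, $\ker\kappa$ is spanned by a derivation $\delta_0$ of $K$ with
$\delta_0(\lambda)=1$, and $\partial|_K=\delta_0$. So $\partial K\subset K$.

Finally $\ell(M)=\dim\Der_{\CC(\lambda)}(K)$ is at most the dimension of the
target of $\kappa$. By evaluation at a general $c$, this is the dimension of
$\Ext^1_{\D_U}(R_cV,R_cV)\simeq\Ext^1_{\D_U}(V,V)=H^1_{\mathrm{dR}}(U,\End V)$.
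\end{proof}

Theorem \ref{thm:field} follows from Proposition \ref{prop:diff} and Corollary
\ref{cor:incl}. Deligne's formula for the Euler characteristic of a connection on
a curve gives:

\begin{corollary}\label{cor:bound}
An irreducible connection of rank $r$ and slopes at most $\mu$, on a curve of
genus $g$ with $n\geq1$ punctures, has level at most $1+r^2(2g-2+n+n\mu)$.
\end{corollary}

\subsection{Absence of Small Generating Families}
Let $C$ be a connected projective curve of genus $g\geq1$ with Jacobian $J$, and
let $o\in C$. Let $\omega$ be a rational $1$-form whose only pole is a double pole
at $o$. Consider the rank one connection $V_C=(\SO,d+\omega)$ on
$C\setminus\{o\}$.

\begin{lemma}\label{lem:Jac}
There is a non-zero $v\in\operatorname{Lie}J$ such that the point
$P_C=\exp((\lambda-1)v)$ of $J(\MM)$ is defined over $\SP(V_C)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Stokes}, the connection $R_cV_C\otimes(\SO,d-c\omega)$ is
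regular at $o$, with trivial local monodromy. So it extends to a flat line bundle
on $C$. Its monodromy is $\gamma\mapsto\exp\big((c-1)\int_\gamma\omega\big)$.
The class of this line bundle in $J$ is $\exp((c-1)v)$, where $v$ is, up to sign,
the image of $[\omega]\in H^1(C,\CC)$ in $H^1(C,\SO)=\operatorname{Lie}J$.
If $v$ were zero, $\omega$ would differ from a holomorphic form by the
differential of a function with a single simple pole. This is impossible for
$g\geq1$.

Over an algebraically closed field $K\supset\CC$, the Picard group of
$C\setminus\{o\}$ is $J(K)$. So the line bundle underlying $T(V_C)$ gives a point
of $J(\SP(V_C))$. Its value at a general $c$ is $\exp((c-1)v)$, and hence it is
$P_C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nongen}]
Let $L\subset\MM$ be the algebraic closure of the compositum of the Painlev\'e
fields of all simple modules of level at most $d$. It is a differential field, by
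Proposition \ref{prop:diff}. Fix $g>d$.

Let $C$ be a curve of genus $g$ whose Jacobian $J$ is simple. We claim that
$P_C\notin J(L)$. Otherwise there are modules $N_1,\dots,N_m$ of level at most $d$
with $P_C\in J(L_m)$, where $L_j$ is the algebraic closure of
$\CC(\lambda)\SP(N_1)\cdots\SP(N_j)$. The point $P_C$ is not defined over
$L_0=\overline{\CC(\lambda)}$. Indeed, it would then give a morphism from a
projective curve to $J$, under which some invariant form pulls back to
$d\lambda$; but $d\lambda$ has poles. Let $j\geq1$ be minimal with
$P_C\in J(L_j)$. Since $J$ is simple, Fact \ref{fact:Kol} shows that
$L_{j-1}(P_C)$ has transcendence degree $g$ over $L_{j-1}$. But $L_j$ has
transcendence degree at most $d$ over $L_{j-1}$. This proves the claim.

A very general curve of genus $g$ has a simple Jacobian, and isogeny classes are
countable. By Torelli's theorem we can choose $2^{\aleph_0}$ curves $C$ of genus
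$g$ whose Jacobians are simple and pairwise non-isogenous. In a finite product of
these Jacobians, an abelian subvariety which maps onto every factor is the whole
product. By Fact \ref{fact:Kol} and the claim, any $n$ of the points $P_C$
therefore generate an extension of $L$ of transcendence degree $ng$. So together
they generate an extension of transcendence degree $2^{\aleph_0}$.

The fields $\SP(N)$, $N\in\N$, generate an extension of $L$ of smaller
transcendence degree. Hence some $P_C$ is not defined over its algebraic closure.
By Lemma \ref{lem:Jac} and Theorem \ref{thm:field}, we have
$V_C\notin\langle\N\rangle$.

Finally, choose a finite morphism $f:C\setminus\{o\}\to\Aff^1$. Over a dense open
subset, $V_C$ is a direct summand of $\bfD f^\ast\bfD f_\ast V_C$, so it is a
constituent of this complex. Hence some constituent of $\bfD f_\ast V_C$ does not
belong to $\langle\N\rangle$.
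\end{proof}

\subsection{The First Painlev\'e Equation}
Put
\[
A(t,y,p)=\begin{pmatrix}-p&x^2+yx+y^2+\frac t2\\ 4(x-y)&p\end{pmatrix},\qquad
B(y)=\begin{pmatrix}0&\frac x2+y\\ 2&0\end{pmatrix}.
\]
Let $N(t,y,p)$ be the module $\CC[x]e_1\oplus\CC[x]e_2$ with
$\nabla=\partial_x-A(t,y,p)$. The module \eqref{eq:Nab} is $N_{a,b}=N(1,a,b)$.

\begin{lemma}
The modules $N_{a,b}$ are simple and pairwise non-isomorphic.
\end{lemma}

\begin{proof}
Give $x^ne_1$ degree $2n$ and $x^ne_2$ degree $2n+1$. Then $x$ raises the degree
of a non-zero element by exactly $2$, and $\nabla$ raises it by exactly $3$. So
$\nabla u$ is never a polynomial multiple of $u\neq0$, and $N_{a,b}$ is simple.

Let $g:N_{a,b}\to N_{a',b'}$ be an isomorphism, and let $n$ be the degree of
$g(e_1)$. The relation $4(x-a)e_2=be_1-\nabla e_1$ shows that $g(e_2)$ has degree
$n+1$. So $g$ raises all degrees by $n$, and $n=0$ since $g$ is bijective. Thus
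$g$ is a constant upper triangular matrix which conjugates $A(1,a,b)$ to
$A(1,a',b')$. Comparing the coefficients of $x^2$ and then of $x$, we see that $g$
is scalar. Hence $(a,b)=(a',b')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PI}]
Let $y(t)$ be the solution of $y''=6y^2+t$ with $y(1)=a$ and $y'(1)=b$. For
$A=A(t,y,y')$ and $B=B(y)$, a direct computation gives
\[
\partial_tA-\partial_xB+[A,B]=0 .
\]
This is the classical Lax pair (see \cite{FIKN06}). It defines a meromorphic flat
bundle near $\mathbb P^1\times\{1\}$, which is good along $x=\infty$ with
irregular values $\pm(\frac45x^{5/2}+tx^{1/2})$. Its inverse image under
$(x,\lambda)\mapsto(\lambda^{2/5}x,\lambda^{4/5})$ has irregular values
$\pm\lambda(\frac45x^{5/2}+x^{1/2})$. By Lemma \ref{lem:family}, for real $c$ near
$1$ we have
\begin{equation}\label{eq:PI}
R_cN_{a,b}\simeq h_c^\ast N\big(t_c,y(t_c),y'(t_c)\big),
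\qquad t_c=c^{4/5},\quad h_c(x)=c^{2/5}x .
\end{equation}

Let $(a_i,b_i)_{1\leq i\leq n}$ and $(\tilde a_i,\tilde b_i)_{1\leq i\leq n}$ be
two lists, each consisting of distinct points. Let $y_i$ and $\tilde y_i$ be the
corresponding solutions, and let $k\subset\CC$ be a countable algebraically closed
field containing all these initial values. By Fact \ref{fact:Nis}, for a general
$c$ the $2n$ numbers $y_i(t_c),y_i'(t_c)$ are algebraically independent over
$k(c)$. So are the $2n$ numbers $\tilde y_i(t_c),\tilde y_i'(t_c)$. Hence some
$\tau\in\Aut(\CC/\overline{k(c)})$ sends the first list of numbers to the second.
It fixes $t_c$ and $h_c$. By \eqref{eq:theta} and \eqref{eq:PI},
\[
R_c\,\Theta_{c,\tau}(N_{a_i,b_i})\simeq(R_cN_{a_i,b_i})^\tau
\simeq R_cN_{\tilde a_i,\tilde b_i}\qquad(1\leq i\leq n).
\]
This proves the first assertion.

If $N_{a,b}$ belonged to the class generated by the others, it would belong to the
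class generated by finitely many of them. By Lemma \ref{lem:finite}, it would have
a finite orbit under the symmetries which fix those. This contradicts the first
assertion.
\end{proof}

\begin{corollary}
Let $\Phi$ be any functor composed of the six operations and of tensor products
with fixed regular holonomic complexes and exponential modules. Then the lengths
of the cohomology modules of $\Phi(N_{a,b})$ do not depend on $(a,b)\in\CC^2$. In
particular its de Rham Betti numbers do not jump at any value of $(a,b)$.
\end{corollary}

\begin{proof}
Symmetries commute with $\Phi$, preserve lengths, and act transitively on the
$N_{a,b}$. For the last assertion, compose $\Phi$ with the direct image to a point.
\end{proof}

\end{document}
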